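\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{\indent \sc Theorem}[section]
\newtheorem{Proposition}[Theorem]{\indent \sc Proposition}
\newtheorem{Corollary}[Theorem]{\indent \sc Corollary}
\newtheorem{Lemma}[Theorem]{\indent \sc Lemma}
\newtheorem{Remark}[Theorem]{\indent \sc Remark}
\newtheorem{Definition}[Theorem]{\indent \sc Definition}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\HO}{\operatorname{H}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\HZ}{\mathrm{H}\mathbb{Z}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\lis}{\mathrm{lis}}
\newcommand{\km}{\mathsf{k}}

\begin{document}
\title{On the Gersten complex of ramified regular local rings\\ with $p$-primary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
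Let $R$ be a regular local ring of mixed characteristic $(0,p)$ which is complete or essentially of finite type over $\Z$, and which contains a primitive $p^r$-th root of unity. We compute the cohomology of its Gersten complexes with $\Z/p^r$-coefficients in terms of the special fiber $Y$, whose singularities are arbitrary. For Milnor $K$-theory, the cohomology in degree $a$ is the Chow group with coefficients $A^{a+2}(Y,K^M_{n-2}/p^r)$. The computation is exact if $R$ is essentially smooth over such a ring of dimension at most $p$. In general it holds up to torsion bounded in terms of $p$ and $\dim R$. As applications, we obtain a necessary and sufficient condition for Gersten's conjecture modulo $p^r$, and counterexamples at every position of the complex.
\end{abstract}

\section{Introduction}
This paper asks when the Gersten conjecture holds at the residue characteristic of a regular local ring, and what the cohomology of the Gersten complex is when it fails. The answer is an invariant of the special fiber, so we introduce that invariant first.

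Fix a prime $p$ and an integer $r>0$, and put $\Lambda=\Z/p^r$. For a field $k$, put $\km_n(k)=K_n^M(k)/p^r$. In characteristic $p$, this is the logarithmic Hodge-Witt group $W_r\Omega^n_{k,\log}$ (\cite{BK}). Let $Y$ be an excellent equidimensional local scheme of characteristic $p$. We write $A^a(Y,n)$ for the cohomology in degree $a$ of the complex
\begin{equation}\label{CY}
C^\bullet(Y,n):\quad
\bigoplus_{y\in Y^{(0)}}\km_n(\kappa(y))\to
\bigoplus_{y\in Y^{(1)}}\km_{n-1}(\kappa(y))\to\cdots .
\end{equation}
Thus $A^n(Y,n)=\CH^n(Y)/p^r$, and $A^a(Y,n)=0$ for $a>n$. For $a>0$, these groups vanish if $Y$ has strict normal crossings, but not in general (\S\ref{LH}).

\vspace{2mm}

We turn to mixed characteristic. A regular local ring of mixed characteristic $(0,p)$ will be called \textit{admissible} if it is a quotient of an excellent regular local ring $(A,\mathfrak{m}_A)$ with $p\notin\mathfrak{m}_A^2$. Complete regular local rings are admissible. So are those essentially of finite type over $\Z$ or over a complete discrete valuation ring.

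Throughout, $R_0$ is an admissible ring of dimension $d$, and $R_0\to R$ is an essentially smooth local homomorphism. The main case is $R=R_0$. We put
\[
X=\spec(R),\qquad U=\spec(R[1/p]),\qquad Y=\spec(R/p).
\]

\begin{Definition}\upshape\label{DefG}
For $b<n$, put $\HO^b(R,n)=\HO^b_{\et}(U,\mu_{p^r}^{\otimes n})$. Put
\[
\HO^n(R,n)=\operatorname{Ker}\Big(\HO^n_{\et}(U,\mu_{p^r}^{\otimes n})
\xrightarrow{\partial}\bigoplus_{y\in Y^{(0)}}\km_{n-1}(\kappa(y))\Big),
\]
where $\partial$ is the tame symbol. For $b\leq n$, the \textit{Gersten complex} $G(b,n)$ is
\[
\HO^b(R,n)\to
\bigoplus_{y\in X^{(0)}}\HO^{b}(\kappa(y),\Lambda(n))\to
\bigoplus_{y\in X^{(1)}}\HO^{b-1}(\kappa(y),\Lambda(n-1))\to\cdots .
\]
The first term is in degree $-1$, and the others are sums of motivic cohomology groups of fields.
\end{Definition}

In degrees $\geq0$, $G(n,n)$ is the Gersten complex of $K^M_n/p^r$. If $R$ is a local ring of a semistable family, then $\HO^b(R,n)=\HO^b_{\et}(R,\mathfrak{T}_r(n))$, and $G(b,n)$ is the Gersten complex of Sato's $p$-adic \'etale Tate twist in degree $b$ (\cite[Definition 4.2.4, Theorem 4.4.7]{SaP}).

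The Gersten conjecture for $K$-theory holds in equal characteristic (\cite{Q}, \cite{Pa}). With finite coefficients, it holds for smooth algebras over a discrete valuation ring (\cite{GiL}, \cite{GL}) and for unramified regular local rings (\cite{Sk}). For $\mathfrak{T}_r(n)$, Sakagaito proved the exactness of the first terms in degree $n+1$ for two-dimensional henselian semistable rings (\cite[Theorem 1.6]{S1}; see also \cite{S2}), and L\"uders treated the smooth case (\cite{Lu}). For general ramified rings the conjecture is false. Feld gave a two-dimensional counterexample with finite coefficients (\cite{Fe}), and an integral one is given in \cite{OA}.

Let $\ell$ be a primitive root modulo $p^2$ if $p$ is odd, and let $\ell=3$ if $p=2$. Define
\[
N(d)=\text{the $p$-part of }\prod_{i=1}^{d-2}(\ell^i-1).
\]
This number does not depend on $r$, and $N(d)=1$ for $d\leq p$. Put $\tilde A^a(Y,n)=A^a(Y,n)$ for $a\geq1$, and $\tilde A^a(Y,n)=0$ for $a\leq0$. Our main result is the following.

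\begin{Theorem}\upshape\label{I1}(Cohomology of the Gersten complex, Theorem \ref{Main})
Suppose that $R$ contains a primitive $p^r$-th root of unity. If $d\leq p$, then for all $a\geq-1$ there are isomorphisms
\begin{equation}\label{F1}
\HO^a(G(n,n))\xrightarrow{\ \sim\ }A^{a+2}(Y,n-2)
\end{equation}
and, for $b<n$, exact sequences
\begin{equation}\label{F2}
0\to\HO^a(G(b,b))\to\HO^a(G(b,n))\to\tilde A^a(Y,b-1)\to0.
\end{equation}
For arbitrary $d$, the kernel and cokernel of (\ref{F1}) are killed by $N(d)^2$, and the homology of (\ref{F2}) is killed by $N(d)$.
\end{Theorem}

The right side of (\ref{F1}) depends only on the reduced scheme $Y_{\mathrm{red}}$. For example, when $d\leq p$, injectivity in weight $3$ fails exactly by $\CH^1(Y)/p^r$, and purity in weight $4$ fails exactly by $\CH^2(Y)/p^r$.

The first application is a criterion.

\begin{Theorem}\upshape\label{I2}(Gersten resolution, Theorem \ref{Crit})
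Suppose that $R$ contains a primitive $p^r$-th root of unity and that $d\leq p$. Then all the complexes $G(b,n)$ are exact if and only if $A^a(Y,n)=0$ for all $a\geq1$ and all $n$. For $p^r\neq2$, this is also equivalent to Gersten's conjecture for $K_*(R;\Z/p^r)$.
\end{Theorem}

The criterion can be evaluated in several cases.

\begin{Theorem}\upshape\label{I3}(Corollaries \ref{Csnc}, \ref{Ctwo} and \ref{Cfail})
Consider rings which contain a primitive $p^r$-th root of unity.
\begin{description}
\item[(i)] The complexes $G(b,n)$ are exact at every point of a strictly semistable family over a complete discrete valuation ring at which at most $p$ components meet. The dimension is arbitrary.
\item[(ii)] If $\dim R=2$, they are all exact if and only if some branch of $Y$ has residue degree prime to $p$. This always holds if the residue field is algebraically closed.
\item[(iii)] For every $p$ and every $a\geq-1$, there exist $r$ and $R$ such that $\HO^a(G(a+4,a+4))\neq0$.
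\end{description}
\end{Theorem}

The isomorphism (\ref{F1}) comes from the cone of the Bott element, whose coniveau spectral sequence has only two rows. The other ingredient is that $N(d)$ kills the motivic cohomology of $R$ above the weight (Theorem \ref{Van}); compare \cite[Proposition 1.5]{S1}. We prove this by comparing two filtrations on $K$-theory by means of Adams operations. This use of Adams operations goes back to Soul\'e and Thomason (\cite{So}, \cite{Th}). A related comparison of filtrations appears in the work of Chen and Ding \cite{ChD}, who prove the vanishing in degree $2n$ assuming resolution of singularities. We do not use resolution.

Three limitations should be stated. First, the root of unity cannot be omitted, since the special fiber of Feld's ring is a cusp with one rational branch. Second, we do not remove the factor $N(d)$ for $d>p$. By Theorem \ref{Main}, removing it is equivalent to the conjectural vanishing of motivic cohomology above the weight. Third, we do not treat $\mathfrak{T}_r(n)$ in degrees $b>n$.

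\subsection*{Notations}
We write $T^{(a)}$ for the set of points of codimension $a$ of a scheme $T$, and $\kappa(y)$ for the residue field at $y$. We put $\km_n=0$ for $n<0$. For a spectrum $C$, we put $\HO^i(C)=\pi_{-i}C$, and we write $C\in D^{\geq n}$ if $\HO^i(C)=0$ for $i<n$. The notation $D^{\leq n}$ is similar. The stable motivic homotopy category of $T$ is $\SH(T)$. For $E\in\SH(S)$ and an $S$-scheme $T$, we write $E_T$ for the pull-back, $E(T)$ for its spectrum of sections, and $E_Z(T)$ for sections with support in $Z$.

\section{Logarithmic Hodge-Witt complexes}\label{LH}
For a field $k$ of characteristic $p$, the groups $K_n(k)$ have no $p$-torsion, and $\km_n(k)\simeq K_n(k;\Lambda)$ (\cite{GL}). Hence (\ref{CY}) is the reduction modulo $p^r$ of Quillen's Gersten complex. Its differentials are given by tame symbols and norms. In this section we compute its cohomology in three cases.

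\begin{Proposition}\upshape\label{Psnc}
Let $Y_1,\dots,Y_s$ be the reduced irreducible components of $Y$. Suppose that $Y_I=\bigcap_{i\in I}Y_i$ is regular of codimension $|I|-1$ for each nonempty set $I$. Then $A^a(Y,n)=0$ for $a\geq1$.
\end{Proposition}
\begin{proof}
Each $Y_I$ is a regular local scheme of characteristic $p$. Its integral Gersten complex is exact in positive degrees by \cite{Pa}, and its terms have no $p$-torsion. So $A^a(Y_I,m)=0$ for $a\geq1$. The sequence of complexes
\[
\cdots\to\bigoplus_{|I|=2}C^{\bullet-1}(Y_I,n-1)\to
\bigoplus_{|I|=1}C^{\bullet}(Y_I,n)\to C^\bullet(Y,n)\to0
\]
is exact. Indeed, at a point $y$ it is the augmented chain complex of the simplex on $\{i\mid y\in Y_i\}$. The term with $|I|=j+1$ is in homological position $j$ and has cohomology only in degree $j$. Therefore $C^\bullet(Y,n)$ has cohomology only in degree $0$.
\end{proof}

\begin{Proposition}\upshape\label{Pcurve}
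Suppose that $\dim Y=1$. Let $\kappa$ be the residue field of its closed point. Let $\kappa_1,\dots,\kappa_s$ be the residue fields of the closed points of the normalization of $Y_{\mathrm{red}}$. Then
\[
A^1(Y,n)=\km_{n-1}(\kappa)\Big/\sum_i N_{\kappa_i/\kappa}\,\km_{n-1}(\kappa_i).
\]
These groups vanish for all $n$ if and only if some $[\kappa_i:\kappa]$ is prime to $p$.
\end{Proposition}
\begin{proof}
The differential is the composite
\[
\bigoplus_{y\in Y^{(0)}}\km_n(\kappa(y))\to\bigoplus_i\km_{n-1}(\kappa_i)\to\km_{n-1}(\kappa).
\]
The first map is surjective, because the normalization is a disjoint union of spectra of semi-local principal ideal domains. This gives the formula. The cokernel is killed by each $[\kappa_i:\kappa]$, and for $n=1$ it is the quotient of $\Lambda$ by these degrees.
\end{proof}

\begin{Proposition}\upshape\label{Pquad}
Let $m\geq2$, and let $Y$ be the localization at the origin of the cone $\sum_{i=1}^m x_iy_i=0$ over $\mathbb{F}_p$. Then $A^{m-1}(Y,m-1)$ surjects onto $\Lambda$.
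\end{Proposition}
\begin{proof}
Let $\tilde Y$ be the blow-up of the closed point. It is a limit of smooth varieties, and its exceptional divisor is the split quadric $Q$ of dimension $2m-2$. We have
\[
\CH^{m-1}(Y)=\operatorname{Coker}\big(\CH^{m-2}(Q)\to\CH^{m-1}(\tilde Y)\big).
\]
Let $h$ be the hyperplane class of $Q$. Restriction to $Q$ induces a map
\[
\CH^{m-1}(Y)\to\CH^{m-1}(Q)/h\cdot\CH^{m-2}(Q)=(\Z l\oplus\Z l')/(l+l')\simeq\Z,
\]
where $l$ and $l'$ are the two classes of maximal linear subspaces. The cone over $l$ maps to a generator.
\end{proof}

\section{Motivic complexes in mixed characteristic}
\subsection{Review on motivic spectra}
We use the following known results.

\begin{description}
\item[(M1)] (\cite{Sp}, \cite{Ba}, \cite[Theorem B.4]{BH}, \cite[Theorems 4.39 and 9.3]{BEM}.)
The spectrum $\KGL\in\SH(\Z)$ is the colimit of its effective covers $f_n\KGL\simeq\Sigma^{2n,n}f_0\KGL$. Its slices are $s_n\KGL\simeq\Sigma^{2n,n}\HZ$. Here $\HZ$ is the zeroth slice of the sphere spectrum, and it represents Bloch's motivic cohomology on schemes smooth over $\Z$ or over a field. For a noetherian scheme $T$ of finite dimension, $f_n\KGL(T)$ is $(n-\dim T)$-connective.

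\item[(M2)] (\cite{GL}, \cite{V}, \cite[Corollary 4.4]{Ge}.)
For a field $k$, the group $\HO^i(k,\Lambda(n))$ is $0$ for $i>n$ and $\km_n(k)$ for $i=n$. In characteristic $p$, it is also $0$ for $i<n$. For a regular $\mathbb{Q}$-algebra, motivic cohomology with coefficients $\Lambda(n)$ agrees with $\HO^i_{\et}(-,\mu_{p^r}^{\otimes n})$ for $i\leq n$. For a local ring essentially smooth over $\Z$, we have $\HO^i(-,\Z(n))=0$ for $i>n$.

\item[(M3)] The purity map of \cite{DJK} for a closed immersion of regular schemes is an equivalence in the following cases: for $\KGL$ (\cite[Theorem 13.6.3]{CD}); for any spectrum pulled back from $\Z$, if the schemes lie over a field (\cite[Appendix C]{DFJK}); and for $\HZ$ along $\spec(\mathbb{F}_p)\to\spec(\Z)$ (\cite[\S8]{FS}).

\item[(M4)] For $E\in\SH(\Z)$ and a ring $B$, put
\[
E^{\lis}(B)=\operatorname*{colim}_{B'\to B}E(B'),
\]
where $B'$ runs through the smooth $\Z$-algebras. Then $\KGL^{\lis}(B)$ is the connective $K$-theory of $B$ (Bhatt--Lurie, \cite[Appendix A]{EHKSY}).

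\item[(M5)] Put $L(n)=(\Sigma^{0,n}\HZ/p^r)^{\lis}$ for $n\geq0$. There is a natural map from $L(n)(B)$ to the syntomic cohomology $R\Gamma_{\mathrm{syn}}(B,\Lambda(n))$. Its cone lies in $D^{\geq n}$ if $B$ is a local ring or a regular $\mathbb{Q}$-algebra (Bouis, \cite{Bo1} and \cite[Corollary 2.12]{Bo2}). If $p$ is invertible in $B$, syntomic cohomology is $R\Gamma_{\et}(B,\mu_{p^r}^{\otimes n})$. If $B$ is regular and flat over $\Z$, the cone of
\[
R\Gamma_{\mathrm{syn}}(B,\Lambda(n))\to R\Gamma_{\et}(B[1/p],\mu_{p^r}^{\otimes n})
\]
lies in $D^{\geq n}$ (Bhatt--Mathew, \cite[Theorem 1.8]{BM}).
\end{description}

If $B$ is local, the colimit in (M4) can be taken over local rings essentially smooth over $\Z$. So (M1) and (M2) show that $L(n)(B)\in D^{\leq n}$ and that $(f_n\KGL)^{\lis}(B)$ is $n$-connective.

Write $R_0=A_0/(t_1,\dots,t_c)$, where $A_0$ is as in the definition of admissibility and $t_1,\dots,t_c$ is a regular sequence. By lifting a standard smooth presentation, we get an essentially smooth local $A_0$-algebra $A$ with $R=A/(t_1,\dots,t_c)$. Then $A$ and $A/p$ are regular. Let $\iota:X\to P=\spec(A)$ be the closed immersion. For $E\in\SH(\Z)$, put
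\[
E^!=\Sigma^{2c,c}\iota^!E_P\in\SH(X).
\]
The Thom class of $(t_1,\dots,t_c)$ gives the purity map $\theta:E_X\to E^!$. It uses no orientation, so it is natural for all morphisms of spectra $E$.

\begin{Lemma}\upshape\label{Pur}
Let $E$ be $\KGL$, $f_n\KGL$ or $s_n\KGL$.
\begin{itemize}
\item[(1)] The map $\theta$ is an equivalence over $U$. If $E=\KGL$, it is an equivalence over $X$.
\item[(2)] For $y\in X^{(a)}$, we have $E^!_y(\spec\mathcal{O}_{X,y})\simeq(\Sigma^{-2a,-a}E)(\kappa(y))$.
\end{itemize}
\end{Lemma}
\begin{proof}
Statement (1) is contained in (M3). Statement (2) follows from purity for the closed point of $\spec(A_y)$. If $y\in U$, this is again (M3). If $y\in Y$, we factor the immersion through the regular scheme $\spec(A_y/p)$. By (M3), it then suffices to prove purity along $\spec(A/p)\to P$.

By Popescu's theorem, $A$ is a filtered colimit of smooth $\Z$-algebras. Smooth base change and continuity reduce us to $\spec(\mathbb{F}_p)\to\spec(\Z)$. There purity holds for $\KGL$ and its slices by (M3). It holds for $\KGL/f_n\KGL$, which is a filtered colimit of finite extensions of slices. Hence it holds for $f_n\KGL$.
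\end{proof}

Put $M(n)=(\Sigma^{0,n}\HZ/p^r)^!$ and $\HO^i(T,n)=\HO^i(M(n)(T))$. By Lemma \ref{Pur}, $\HO^i(U,n)$ is the motivic cohomology of $U$, and the coniveau spectral sequence has the form
\begin{equation}\label{con}
E_1^{a,b}=\bigoplus_{y\in X^{(a)}}\HO^{b-a}(\kappa(y),\Lambda(n-a))
\ \Rightarrow\ \HO^{a+b}(X,n).
\end{equation}
By (M2), the rows $b>n$ vanish, and only points of $U$ contribute to the rows $b<n$. We write $C^\bullet(X,n)$ for the row $b=n$, and $A^a(X,n)$ for its cohomology. We use the same notation for $U$.

The maps $s_n\KGL\leftarrow f_n\KGL\to\KGL$ induce a morphism from $C^\bullet(X,n)$ to Quillen's Gersten complex of $K_n(-;\Lambda)$. On each term it is the natural map $\km_{n-a}\to K_{n-a}(-;\Lambda)$, which is bijective at the points of $Y$. So the differentials into points of $Y$ are the usual ones, as are those within $U$. We obtain an exact sequence
\begin{equation}\label{ses}
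0\to C^{\bullet-1}(Y,n-1)\to C^\bullet(X,n)\to C^\bullet(U,n)\to0.
\end{equation}
With supports in $Y$, the spectral sequence (\ref{con}) has a single row. Hence
\begin{equation}\label{supp}
\HO^i_Y(X,n)=A^{i-n-1}(Y,n-1).
\end{equation}
The localization sequence and (M2) now give $\HO^b(X,n)=\HO^b(R,n)$ for $b\leq n$. Thus $G(b,n)$ is the $b$-th row of (\ref{con}), augmented by $\HO^b(X,n)$.

\subsection{Vanishing above the weight}
No roots of unity are needed in this subsection. The following lemma is a variant of the argument of Gillet and Levine \cite{GiL}.

\begin{Lemma}\upshape\label{Inj}
Let $S$ be a noetherian local scheme, $T$ a smooth $S$-scheme, and $x$ a point of its closed fiber. Let $\eta$ be the generic point of the component of that fiber through $x$. For an $\HZ$-module $E\in\SH(S)$, the map $\pi_*E(\mathcal{O}_{T,x})\to\pi_*E(\mathcal{O}_{T,\eta})$ is injective.
\end{Lemma}
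\begin{proof}
Take a class in the kernel. After shrinking, $T$ is affine with irreducible closed fiber, of dimension $m$ say. The class comes from some $\alpha\in\pi_*E_Z(T)$, where $Z$ is a principal closed subscheme not containing $\eta$. By specializing $x$, we may assume that it is a closed point. We may also assume that $x\in Z$, so that $m\geq1$.

After shrinking $T$ around $x$, there is a smooth map $T\to\mathbb{A}^{m-1}_S$ which is quasi-finite on $Z$. It suffices to construct it on the closed fiber. Over an infinite field, take a general linear projection. Over a finite field, take $m-1$ regular parameters at $x$ which cut out a curve not contained in $Z$.

Put $V=\spec\mathcal{O}_{T,x}$ and $C=T\times_{\mathbb{A}_S^{m-1}}V$. Then $C\to V$ is a smooth affine curve with a diagonal section $s$, and the preimage $Z_C$ of $Z$ is quasi-finite over $V$. Let $Z'\subset C$ be the union of $Z_C$ and the first infinitesimal neighborhood of $s(V)$. By Zariski's main theorem, $Z'$ is open in a finite $V$-scheme $\bar Z$.

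The subscheme $s(V)$ is closed in $\bar Z$, has a locally principal ideal, and misses $\bar Z\setminus Z'$. Since $\bar Z$ is semi-local, the Chinese remainder theorem gives a generator $\bar f$ of this ideal which equals $1$ on $\bar Z\setminus Z'$. Lift $\bar f|_{Z'}$ to a function $f$ on $C$. Its zero scheme is the disjoint union of $s(V)$ and a subscheme which misses $Z_C$.

Put $g=(1-\lambda)f+\lambda$ on $C\times\mathbb{A}^1$, and let $W$ be the zero scheme of $g$ on $Z_C\times\mathbb{A}^1$. The function $(1-\lambda)\bar f+\lambda$ has no zeros on $(\bar Z\setminus Z')\times\mathbb{A}^1$. Hence $W$ is finite over $V\times\mathbb{A}^1$. The product of $\alpha$ with the Thom class of $g$ has support in $W$. Apply to it the trace map of the smooth curve,
\[
(\Sigma^{2,1}E)_W(C\times\mathbb{A}^1)\to E(V\times\mathbb{A}^1),
\]
which commutes with base change. At $\lambda=1$ the result is $0$. At $\lambda=0$ it is $s^*\alpha=\alpha|_V$, by the projection formula. So $\alpha|_V=0$ by homotopy invariance.
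\end{proof}

\begin{Theorem}\upshape\label{Van}
For all $i>n$, the group $\HO^i(X,n)$ is killed by $N(d)$.
\end{Theorem}
\begin{proof}
By smooth base change, $M(n)$ is pulled back from $\spec(R_0)$. By Lemma \ref{Inj}, we may replace $R$ by its localization at the generic point of the closed fiber over $R_0$. So we assume that $\dim R=d$.

For $E\in\SH(\Z)$, put
\[
\Delta(E)=\operatorname{Cone}\big(E^{\lis}(R)\to E(X)\xrightarrow{\theta}E^!(X)\big)/p^r.
\]
The functor $\Delta$ commutes with colimits. Put $F_n=\Delta(f_n\KGL)$ and $S_n=\Delta(s_n\KGL)$. We have triangles $F_{n+1}\to F_n\to S_n$. Moreover $S_n=D(n)[2n]$, where
\[
D(n)=\operatorname{Cone}\big(L(n)(R)\to M(n)(X)\big).
\]
Since $L(n)(R)\in D^{\leq n}$, we have $\HO^i(X,n)\simeq\HO^i(D(n))$ for $i>n$. So it suffices to show that $N(d)$ kills $\pi_*S_n$.

\textit{Step 1. We have $\pi_jS_n=0$ unless $n-d+1\leq j\leq n$, and $S_n=0$ for $n<0$.}

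For $n<0$, both terms of $D(n)$ vanish. Let $n\geq0$. We must show that $D(n)$ lies in degrees $n,\dots,n+d-1$.

By (\ref{con}), $\HO^i(X,n)=0$ for $i>n+d$, and $\HO^{n+d}(X,n)=A^d(X,n)$. Let $x_1,\dots,x_d$ be regular parameters of $R$, and let $u_1,\dots,u_{n-d}$ be units. The symbol $\{x_1,u_1,\dots,u_{n-d}\}$ on the curve $x_2=\dots=x_d=0$ has boundary $\pm\{\bar u_1,\dots,\bar u_{n-d}\}$. Hence $A^d(X,n)=0$, and this gives the upper bound.

The ring $R[1/p]$ is a filtered colimit of smooth $\Z$-algebras, so $L(n)(R[1/p])=M(n)(U)$. Consider the maps
\[
L(n)(R)\xrightarrow{u}M(n)(X)\xrightarrow{v}M(n)(U)\xrightarrow{w}R\Gamma_{\et}(U,\mu_{p^r}^{\otimes n}).
\]
By naturality, $wvu$ factors through $R\Gamma_{\mathrm{syn}}(R,\Lambda(n))$. By (M5), the cones of $wvu$ and $w$ lie in $D^{\geq n}$. So the cone of $vu$ lies in $D^{\geq n}$. The cone of $v$ lies in $D^{\geq n}$ by (\ref{supp}). Therefore $D(n)\in D^{\geq n}$.

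\textit{Step 2. We have $F_0=0$, and $\pi_jF_n=0$ for $n\gg j$.}

By (M4) and Lemma \ref{Pur} (1), $\Delta(\KGL)=0$. This spectrum is the colimit of the $F_n$ as $n\to-\infty$, and $F_0\simeq F_n$ for $n<0$ by Step 1. So $F_0=0$. Next, $(f_n\KGL)^!(X)$ is the fiber of
\[
f_{n+c}\KGL(P)\to f_{n+c}\KGL(P\setminus X).
\]
By (M1), its connectivity tends to infinity with $n$. The same holds for $(f_n\KGL)^{\lis}(R)$.

\textit{Step 3. Adams operations.}

Let $\psi$ be the stable Adams operation $\psi^\ell$ on $\KGL[1/\ell]$ (\cite{Ri}). By (M1), the endomorphism ring of $s_n\KGL[1/\ell]$ is $\Z[1/\ell]$. Evaluating on the $n$-th power of the periodicity class shows that $s_n\psi=\ell^n$. Since $\ell$ is prime to $p$, the operation $\psi$ acts on the tower $F_\bullet$, and it acts on $\pi_*S_n$ by $\ell^n$.

Fix $j$ with $n-d+1\leq j\leq n$, and put $a=n-j$. We have the exact sequence
\[
\pi_jF_n\to\pi_jS_n\to\pi_{j-1}F_{n+1}.
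\]
Since $F_0=0$, the left group has a finite $\psi$-stable filtration by subquotients of the groups $\pi_{j+1}S_m$ with $m<n$. By Step 1, only $j+1\leq m\leq n-1$ contribute. By Step 2, the right group has a finite $\psi$-stable filtration by subquotients of the groups $\pi_{j-1}S_m$ with $m>n$. Only $n+1\leq m\leq j+d-2$ contribute.

So $\pi_jS_n$ is killed by the product of the operators $\psi-\ell^m$ over these two ranges. Up to a sign and a power of $\ell$, this product acts as
\[
\prod_{i=1}^{a-1}(\ell^i-1)\cdot\prod_{i=1}^{d-2-a}(\ell^i-1).
\]
Gaussian binomial coefficients are integers, so this number divides $\prod_{i=1}^{d-2}(\ell^i-1)$. As $\pi_jS_n$ is a $p$-primary group, it is killed by $N(d)$.
\end{proof}

\subsection{Gersten-type conjecture}
From now on, $R$ contains a primitive $p^r$-th root of unity $\zeta$. Choose a class $\tau\in\HO^0(\Z_{(p)}[\zeta],\Lambda(1))$ whose Bockstein is the class of the unit $\zeta$. Multiplication by this Bott element gives maps $\tau:M(n-1)\to M(n)$.

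\begin{Theorem}\upshape\label{Main}
Let $N$ be an integer which kills $\HO^i(X,n)$ for all $i>n$, for instance $N=N(d)$. Let $a\geq-1$.
\begin{itemize}
\item[(1)] There is a homomorphism $\delta:\HO^a(G(n,n))\to A^{a+2}(Y,n-2)$ whose kernel and cokernel are killed by $N^2$.
\item[(2)] For $b<n$, there is a complex
\[
0\to\HO^a(G(b,b))\xrightarrow{\tau^{n-b}}\HO^a(G(b,n))\xrightarrow{\partial}\tilde A^a(Y,b-1)\to0
\]
whose homology is killed by $N$.
\item[(3)] The maps $\delta$ are bijective for all $a$ and $n$ if and only if $\HO^i(X,n)=0$ for all $i>n$.
\end{itemize}
\end{Theorem}
\begin{proof}
(1) Let $\bar M(n)$ be the cone of $\tau:M(n-1)\to M(n)$, and put $\bar H^i=\HO^i(\bar M(n)(X))$. We have an exact sequence
\begin{equation}\label{bott}
\HO^i(X,n-1)\xrightarrow{\tau}\HO^i(X,n)\xrightarrow{\rho}\bar H^i\to\HO^{i+1}(X,n-1).
\end{equation}
So $N^2$ kills $\bar H^i$ for $i>n$. For $i=n$, the kernel and the cokernel of $\rho$ are killed by $N$.

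We compute the local cohomology of $\bar M(n)$ at $y\in X^{(a)}$ from Lemma \ref{Pur} and (M2).
\begin{itemize}
\item Let $y\in U$. Then $\tau:\HO^i(\kappa(y),\Lambda(m-1))\to\HO^i(\kappa(y),\Lambda(m))$ is bijective for $i\leq m-1$. So the only nonzero group is $\km_{n-a}(\kappa(y))$, in degree $a+n$.
\item Let $y\in Y$. Then $M(n)$ contributes only $\km_{n-a}(\kappa(y))$, in degree $a+n$. The shift $M(n-1)[1]$ contributes only $\km_{n-1-a}(\kappa(y))$, in degree $a+n-2$.
\end{itemize}
Hence the coniveau spectral sequence of $\bar M(n)$ has two nonzero rows. The map $M(n)\to\bar M(n)$ identifies the row $n$ with $C^\bullet(X,n)$. The map $\bar M(n)\to M(n-1)[1]$ identifies the row $n-2$ with the subcomplex $C^{\bullet-1}(Y,n-2)$ of $C^\bullet(X,n-1)$. The only higher differential is $d_3$, and we get a long exact sequence
\begin{equation}\label{two}
A^{a+1}(Y,n-2)\to\bar H^{n+a}\to A^a(X,n)\xrightarrow{d_3}A^{a+2}(Y,n-2)\to\bar H^{n+a+1}.
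\end{equation}

For $a\geq1$, we have $\HO^a(G(n,n))=A^a(X,n)$. We take $\delta=d_3$, and the assertion follows from (\ref{two}).

For $a=0$, the augmentation $\HO^n(X,n)\to A^0(X,n)$ factors through $\rho$. So $d_3$ induces a map $\delta$ on its cokernel $\HO^0(G(n,n))$. The kernel of $\delta$ is a quotient of $\operatorname{Coker}\rho$, and its cokernel embeds in $\bar H^{n+1}$.

For $a=-1$, the sequence (\ref{two}) identifies $A^1(Y,n-2)$ with the kernel of $\bar H^n\to A^0(X,n)$. Hence $\HO^{-1}(G(n,n))=\rho^{-1}(A^1(Y,n-2))$. We take for $\delta$ the restriction of $\rho$. Its kernel and cokernel are killed by $N$.

(2) Let $b<n$. By (M2), multiplication by $\tau^{n-b}$ identifies $G(b,n)$ with the complex $\HO^b(U,b)\to C^\bullet(U,b)$. The map $\tau^{n-b}:G(b,b)\to G(b,n)$ then becomes restriction to $U$. By (\ref{supp}), we have an exact sequence
\[
0\to\HO^b(X,b)\to\HO^b(U,b)\xrightarrow{\partial}A^0(Y,b-1)\to\HO^{b+1}(X,b).
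\]
Let $I$ be the image of $\partial$. By this sequence and (\ref{ses}), the cone of $G(b,b)\to G(b,n)$ is quasi-isomorphic to
\[
J=\big[\,I\to C^0(Y,b-1)\to C^1(Y,b-1)\to\cdots\big],
\]
with $I$ in degree $-1$. We have $\HO^a(J)=0$ for $a<0$. The group $\HO^0(J)$ embeds in $\HO^{b+1}(X,b)$, so it is killed by $N$. For $a\geq1$, we have $\HO^a(J)=A^a(Y,b-1)$, and the connecting map to $\HO^{a+1}(G(b,b))$ is, up to sign, the composite
\[
\HO_Y^{a+b+1}(X,b)\to\HO^{a+b+1}(X,b)\to A^{a+1}(X,b).
\]
Its image is killed by $N$. The long exact sequence of the cone gives (2).

(3) If the groups vanish, take $N=1$ in (1). Conversely, suppose that all the maps $\delta$ are bijective. By (\ref{two}), $\bar H^i=0$ for $i>n$, in every weight $n$. By (\ref{bott}), $\tau:\HO^i(X,n-1)\to\HO^i(X,n)$ is then surjective for $i>n$. These groups vanish in negative weights, so they vanish for all $n<i$ by induction on $n$.
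\end{proof}

\section{Applications}
We keep the assumption that $R$ contains a primitive $p^r$-th root of unity $\zeta$. Let $Q_j^\bullet$ be Quillen's Gersten complex, with terms
\[
Q_j^a=\bigoplus_{y\in X^{(a)}}K_{j-a}(\kappa(y);\Lambda).
\]
Gersten's conjecture for $K_*(R;\Lambda)$ asserts that $0\to K_j(R;\Lambda)\to Q_j^\bullet$ is exact for all $j$.

\begin{Lemma}\upshape\label{Kdec}
If $p^r\neq2$, then
\[
Q_j^\bullet\simeq C^\bullet(X,j)\oplus\bigoplus_{i\geq1}C^\bullet(U,j-2i).
\]
Hence $\HO^a(Q_j^\bullet)\simeq\bigoplus_{i\geq0}\HO^a(G(j-2i,j-i))$ for $a\geq1$.
\end{Lemma}
\begin{proof}
Let $\beta\in K_2(\Z_{(p)}[\zeta];\Lambda)$ be the Bott element. Composing $C^\bullet(X,j-2i)\to Q_{j-2i}^\bullet$ with $i$ multiplications by $\beta$ gives a morphism to $Q_j^\bullet$. Since $K_2(\mathbb{F}_p;\Lambda)=0$, the element $\beta$ acts as zero at the points of $Y$. So this morphism factors through $C^\bullet(U,j-2i)$ for $i\geq1$.

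The sum of these morphisms is bijective at the points of $Y$ by \cite{GL}. It is bijective at the points of $U$, because $K_*(k;\Lambda)=\bigoplus_{i\geq0}\beta^i\,\km_{*-2i}(k)$ for a field $k$ of characteristic $0$ containing $\zeta$ (\cite[VI, \S4]{We}).
\end{proof}

\begin{Theorem}\upshape\label{Crit}
The following conditions (a) and (b) are equivalent. If $p^r\neq2$, they are also equivalent to (c).
\begin{itemize}
\item[(a)] The complex $G(b,n)$ is exact for all $b\leq n$.
\item[(b)] We have $A^a(Y,n)=0$ for all $a\geq1$ and all $n$, and $\HO^i(X,n)=0$ for all $i>n$.
\item[(c)] Gersten's conjecture holds for $K_*(R;\Lambda)$.
\end{itemize}
If $d\leq p$, the second condition in (b) always holds.
\end{Theorem}
\begin{proof}
Condition (b) implies (a) by Theorem \ref{Main} with $N=1$. Assume (a). Then $A^a(X,n)=A^a(U,n)=0$ for $a\geq1$. So $A^a(Y,n-1)=0$ for $a\geq1$ by (\ref{ses}), and $\HO^i(X,n)=0$ for $i>n$ by (\ref{con}).

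If all rows of a coniveau spectral sequence are exact in positive degrees, then it degenerates, and the augmented rows are exact. So (a) and (c) can both be tested in degrees $a\geq1$. They are therefore equivalent by Lemma \ref{Kdec}. The last assertion is Theorem \ref{Van}.
\end{proof}

By a \textit{strictly semistable family} over a discrete valuation ring $B$ with uniformizer $\pi$, we mean a scheme which is Zariski locally smooth over a ring $B[x_1,\dots,x_s]/(x_1\cdots x_s-\pi)$.

\begin{Corollary}\upshape\label{Csnc}
Suppose that $Y_{\mathrm{red}}$ is a divisor with strict normal crossings. Then the cohomology of every $G(b,n)$ is killed by $N(d)^3$.

In particular, let $R$ be a local ring of a strictly semistable family over a complete discrete valuation ring $B$ containing $\zeta$. If $Y$ has $s$ components with $1\leq s\leq p$, then all $G(b,n)$ are exact.
\end{Corollary}
\begin{proof}
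The first statement follows from Proposition \ref{Psnc} and Theorem \ref{Main}. For the second, let $R_0$ be the local ring of $B[x_1,\dots,x_s]/(x_1\cdots x_s-\pi)$ at the origin. Then $d=s$ and $N(d)=1$.
\end{proof}

\begin{Corollary}\upshape\label{Ctwo}
Let $\dim R=2$, with $p$ arbitrary. Let $\kappa$ and $\kappa_i$ be as in Proposition \ref{Pcurve}. Then, for $b\leq n$,
\[
\HO^{-1}(G(b,n))\simeq\km_{b-3}(\kappa)\Big/\sum_iN_{\kappa_i/\kappa}\,\km_{b-3}(\kappa_i).
\]
All the complexes $G(b,n)$ are exact if and only if some $[\kappa_i:\kappa]$ is prime to $p$.
\end{Corollary}
\begin{proof}
We have $N(d)=1$. Apply Theorems \ref{Main} and \ref{Crit}, and Proposition \ref{Pcurve}.
\end{proof}

\begin{Remark}\upshape
Strictness is needed in Proposition \ref{Psnc} and Corollary \ref{Csnc}. Let $p^r=2$, and let $R$ be the local ring of $\Z_2[x,y]/(x^2+xy+y^2-2)$ at $(x,y)$. This is a semistable curve. The normalization of $Y$ has one closed point, with residue field $\mathbb{F}_4$. So $A^1(Y,1)=\Z/2$, and the map
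\[
\HO^3_{\et}(R,\mathfrak{T}_1(3))\to\HO^3_{\et}(\operatorname{Frac}R,\mu_2^{\otimes3})
\]
has kernel $\Z/2$. The same example shows that \cite[Corollary 2.4]{S1} must be read for varieties with smooth components, as in the proofs given there.
\end{Remark}

\begin{Corollary}\upshape\label{Cfail}
Let $m\geq2$, and let $R$ be the local ring at the origin of the special fiber of
\[
\Z_{(p)}[\zeta][x_1,\dots,x_m,y_1,\dots,y_m]\Big/\Big(\sum_{i=1}^mx_iy_i-(1-\zeta)\Big).
\]
If $p^r>N(2m)^2$, for instance if $p>2m$, then
\[
\HO^{m-3}(G(m+1,m+1))\neq0.
\]
For $m=3$, this gives a class in $K_4^M(\operatorname{Frac}R)/p^r$ which has trivial tame symbol at every prime of height one, but does not come from $\HO^4_{\et}(R[1/p],\mu_{p^r}^{\otimes4})$.
\end{Corollary}
\begin{proof}
The ring $R$ is regular of dimension $2m$, and $Y$ is the cone of Proposition \ref{Pquad}. So $N(2m)^2$ does not kill $A^{m-1}(Y,m-1)$. By Theorem \ref{Main} (1), the map $\delta$ to this group is nonzero.
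\end{proof}

\end{document}
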